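\documentclass{amsart}
\usepackage{amssymb}
\usepackage{mathrsfs}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\p}{\mathbb P}
\newcommand{\mL}{\mathscr L}
\newcommand{\OO}{\mathcal O}
\newcommand{\DD}{\mathcal D}
\newcommand{\BB}{\mathcal B}
\newcommand{\TT}{\mathcal T}
\newcommand{\FF}{\mathcal F}
\newcommand{\HH}{\mathcal H}
\newcommand{\MM}{\mathcal M}
\newcommand{\g}{\mathfrak g}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fn}{\mathfrak n}
\newcommand{\ft}{\mathfrak t}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\gr}{gr}

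\begin{document}

\title{Horn's inequalities for wonderful varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On a wonderful variety $X$ of a complex semisimple group, each globally generated line bundle $\lambda$ has a distinguished simple module of sections $V_\lambda$. We ask which modules $V_\nu$ occur in a product $V_\lambda V_\mu$. We prove that $(\lambda,\mu,\nu)$ always satisfies Horn's inequalities for the little Weyl group of $X$, up to an explicit error depending only on the group. For a large class of varieties, including the symmetric ones and all those whose spherical roots are simple roots, there is no error and these inequalities describe the products asymptotically. We also prove a Hermitian form of the Lax conjecture for every semisimple Lie algebra.
\end{abstract}

\maketitle

\section{Introduction}

The spaces of sections of line bundles on a wonderful $G$-variety $X$ are completely known as $G$-modules (\cite{Br89}). They are sums of simple modules $V_\lambda$, one for each globally generated line bundle $\lambda$. These are the linear systems which map $X$ to the projective space of a simple module, and Pezzini determined in \cite{Pe07} when they give closed immersions. Much less is known about their multiplication. The products $V_\lambda V_\mu$ govern the homogeneous coordinate rings of Pezzini's immersions, and also the multiplication of simple modules of functions on any spherical homogeneous space (see \cite[Section 9]{BGM16}).

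The basic general result is due to Brion and Knop (\cite{Br90}, \cite{Kn94a}): if $V_\nu\subseteq V_\lambda V_\mu$ then $\lambda+\mu-\nu$ is a sum of spherical roots, and these are the simple roots of a root system, with Weyl group $W_X$. The surjectivity of the multiplication of \emph{complete} linear systems has been proved for several families (\cite{CM04}, \cite{BGM16}), but it does not determine the individual products. For those, Graham and Hunziker (\cite{GH09}) and Bravi and Gandini (\cite{BG21}) proposed rules for certain reductive spherical pairs, mainly with spherical roots of type $\mathsf A$, and proved them in special cases. These rules involve tensor products for a group having Weyl group $W_X$.

In this paper we show that such a relation exists for every wonderful variety. The first part of our main theorem (theorem \ref{thm:main}) says that if $V_\nu\subseteq V_\lambda V_\mu$, then $\nu$ lies within distance $2|\rho|$ of the Horn polytope of $\lambda$ and $\mu$ for the group $W_X$. This is in general much more restrictive than what follows from the spherical roots and the tensor products of $G$ (section \ref{sect:examples}). The second part is an asymptotic converse. It requires a condition on the boundary divisors of $X$, which holds for instance if $X$ is symmetric, or if its spherical roots are simple roots of $G$. We expect the converse to hold without this condition, but we have not proved it.

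No classification is used. From a sequence of non-zero products we obtain a pencil of Hermitian covectors at a single point of $X$, and we realize its image under Knop's invariant moment map by a Hermitian pencil in a Lie algebra with Weyl group $W_X$. Reduction modulo $p$ then gives a statement on each single product. For the converse we show that the products can stop only near a supporting hyperplane of the Horn cone, using invariant differential operators on the boundary divisors.

\section{Definitions}\label{sect:def}

\subsection{Wonderful varieties}
Let $G$ be a simply connected semisimple group over $\C$, with opposite Borel subgroups $B,B_-$, maximal torus $T=B\cap B_-$, simple roots $S$ and Weyl group $W$. Let $\rho$ be the half-sum of the positive roots, and fix a $W$-invariant scalar product on weights.

A smooth projective $G$-variety $X$ is \emph{wonderful} if it has an open orbit whose complement is a union of smooth prime divisors with normal crossings and non-empty intersection, and if the closures of the other orbits are the partial intersections of these divisors. The boundary divisors $X_\sigma$ are indexed by the set $\Sigma$ of \emph{spherical roots}. The other $B$-stable prime divisors are the \emph{colours}, and form a set $\Delta$. We refer to \cite{Lu01} for these notions.

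Each spherical root is a non-negative combination of simple roots, and $\Sigma$ is a basis of a root system. Its Weyl group is the \emph{little Weyl group} $W_X$. We denote by $\g_X$ the semisimple Lie algebra with this root system.

A wonderful variety is a \emph{parabolic induction} by means of a parabolic subgroup $Q$ if it has the form $G\times_QY$, where the radical of $Q$ acts trivially on $Y$.

\subsection{Line bundles}\label{subsect:linebundles}
We recall the results of \cite{Br89}, in the form of \cite[Section 1]{BGM16}. The group $\Lambda=\Pic(X)$ is $\Z\Delta$, and the line bundle $\mL_\lambda$ is globally generated if and only if $\lambda\in\N\Delta$. Put $C=\R_{\geq0}\Delta$, with interior $C^\circ$.

For $\lambda\in\N\Delta$, the canonical section $f_\lambda$ is a $B$-eigenvector. Its weight $\omega(\lambda)$ is linear in $\lambda$, and it generates a simple module $V_\lambda$ without base points. We identify $\sigma\in\Sigma$ with the class of $X_\sigma$, so that $\omega(\sigma)=\sigma$. For $\gamma\in\N\Sigma$ let $s^\gamma$ be the canonical section of the corresponding $G$-stable divisor. Then
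\[
\Gamma_\lambda:=\Gamma(X,\mL_\lambda)=\bigoplus_{\nu\in\N\Delta,\ \lambda-\nu\in\N\Sigma}s^{\lambda-\nu}V_\nu .
\]
Pulling back along an orbit map $G\to X$ with open image, we may view all sections as functions on $G$, in such a way that each $s^\gamma$ becomes $1$. Accordingly we often omit the factors $s^\gamma$.

\begin{definition}
We denote by $\MM_X$ the set of triples $(\lambda,\mu,\nu)\in(\N\Delta)^3$ such that $V_\nu\subseteq V_\lambda V_\mu$.
\end{definition}

We write $(\lambda,\chi)$ for $(\omega(\lambda),\chi)$. Let $\bar\lambda$ and $\bar\rho$ be the orthogonal projections of $\omega(\lambda)$ and $\rho$ on $\R\Sigma$. Then $\bar\lambda$ is dominant for $\Sigma$ if $\lambda\in C$, and strictly dominant if $\lambda\in C^\circ$. The group $W_X$ acts on $\Lambda_\R$ by $w\lambda=\lambda+w\bar\lambda-\bar\lambda$, and we put $w\cdot\lambda=w(\lambda+\bar\rho)-\bar\rho$.

\subsection{Horn cones}
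Fix a compact form $\mathfrak k$ of a semisimple Lie algebra, and call the elements of $i\mathfrak k$ \emph{Hermitian}. Such an element is conjugate to a unique real dominant weight, its \emph{spectrum}. The \emph{Horn cone} is the set of triples of spectra of $A$, $A'$, $A+A'$, for $A,A'$ Hermitian. It is a convex polyhedral cone, and it contains the triple of highest weights of any inclusion $V''\subseteq V\otimes V'$ of simple modules (see \cite{Ku14}, also for its defining inequalities). It depends only on the Weyl group (\cite{KLM09}).

\begin{definition}
Consider the triples $(\lambda,\mu,\nu)\in C^3$ with $\lambda+\mu-\nu\in\R\Sigma$. Such a triple belongs to $\HH_X$ if $(\bar\lambda,\bar\mu,\bar\nu)$ is in the Horn cone of $\g_X$. It belongs to $\HH_G$ if $(\omega(\lambda),\omega(\mu),\omega(\nu))$ is in the Horn cone of $\g$.
\end{definition}

Using convexity and the $\mathfrak{sl}_2$-subalgebras of the simple roots of $\g_X$, we get:
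\begin{equation}\label{eq:vertex}
(\lambda,\mu,\lambda+\mu-\gamma)\in\HH_X\quad\text{for $\lambda,\mu\in C^\circ$ and all small }\gamma\in\R_{\geq0}\Sigma .
\end{equation}

\subsection{Differential operators}\label{subsect:operators}
Let $\widehat X\to X$ be the relative spectrum of $\bigoplus_{\lambda\in\Lambda}\mL_\lambda$. It is a principal bundle under a torus with Lie algebra $\fc=\Hom(\Lambda,\C)$. It is also quasi-affine, and spherical under the product of $G$ and this torus. Put $\hat\g=\g\oplus\fc$.

The torus-invariant vector fields on $\widehat X$ which are tangent to the boundary form a locally free sheaf $\TT$ on $X$, generated by $\hat\g$ (see \cite{BB96}). So the total space $E$ of $\TT^*$ is closed in $X\times\hat\g^*$, and the moment map $\Phi\colon E\to\hat\g^*$ is proper. Let $\DD$ be the sheaf of operators generated by $\OO_X$ and $\TT$. It acts on every $\mL_\lambda$, and $\gr\DD=\Sym\TT$. Put $Z=\Gamma(X,\DD)^G$ and
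\[
\fa=\{(\nu,\lambda)\in\Lambda_\C\times\Lambda_\C\;|\;\lambda-\nu\in\C\Sigma\}.
\]
We let $W_X$ act on the first coordinate, and we embed $\fa$ in $\ft^*\oplus\fc^*$ by $(\nu,\lambda)\mapsto(\omega(\nu),\lambda)$. If $\nu\in\N\Delta$ and $\gamma\in\N\Sigma$, we call $\chi=(\nu,\nu+\gamma)$ an \emph{integral point}, and we put $V_\chi=s^\gamma V_\nu$ and $f_\chi=s^\gamma f_\nu$. If $g^{-1}y$ is in the open $B$-orbit, the covector $d\log(gf_\chi)(y)\in E_y$ is linear in $\chi$, and thus makes sense for all $\chi\in\fa$.

We use the following results of Knop, applied to $\widehat X$.

\begin{prop}\label{prop:knop} \cite{Kn90}, \cite{Kn94a}, \cite{Kn94b}
\begin{enumerate}
\item The group $W_X$ embeds in $W$ in such a way that $\omega(w\lambda)=w\omega(\lambda)$ and $\omega(w\cdot\lambda)=w(\omega(\lambda)+\rho)-\rho$.
\item Each $z\in Z$ acts on $V_\chi$ by a scalar $z(\chi)$. This identifies $Z$ with the algebra of polynomials on $\fa$ invariant under the dot action of $W_X$, and order with degree.
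\item There is a morphism $\Psi\colon E\to\fa/W_X$ such that the symbol of $z\in Z$ is the pull-back of the top homogeneous part of $z$. The points $\Psi(e)$ and $\Phi(e)$ have the same image in $(\ft^*\oplus\fc^*)/W$.
\item The points $(d\log(gf_\chi)(y),\chi)$ are dense in $E\times_{\fa/W_X}\fa$.
\end{enumerate}
\end{prop}

Finally let $\BB=\DD\otimes_{\OO_X}\DD$, where both factors are viewed as left $\OO_X$-modules. This is a sheaf of bidifferential operators: $P\otimes P'$ sends $f\otimes f'$ to $P(f)P'(f')$. The section $m=1\otimes1$ is the multiplication. Composition makes $\mL_\eta\otimes\BB$ a left $\DD$-module and a right $\DD\otimes_\C\DD$-module, and the two actions commute.

\section{Products of simple linear systems}

\subsection{Main theorem}
We will consider the following condition on $X$:
\begin{itemize}
\item[(P)] for each $\sigma\in\Sigma$ there is a simple root $\alpha$ in the support of $\sigma$ such that $X_\sigma$ is a parabolic induction by means of the maximal parabolic subgroup containing $B_-$ and associated to $S\setminus\{\alpha\}$.
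\end{itemize}
By Luna's criterion (\cite[3.4]{Lu01}), this means that the support of each spherical root contains a simple root which moves a colour and lies in the support of no other spherical root. So (P) holds for symmetric varieties, for varieties of rank $1$, and whenever $\Sigma\subseteq S$. The last class includes the varieties whose generic stabilizer lies in a Borel subgroup, and those attached to the branching problems $GL_n\subset GL_{n+1}$ and $SO_n\subset SO_{n+1}$.

\begin{thm}\label{thm:main}
Let $X$ be a wonderful $G$-variety.
\begin{enumerate}
\item If $V_\nu\subseteq V_\lambda V_\mu$, there exists $\nu^*$ such that $(\lambda,\mu,\nu^*)\in\HH_X$ and $|\nu-\nu^*|\leq2|\rho|$.
\item Suppose that $X$ satisfies {\rm(P)}. Then $\MM_X\subseteq\HH_X=\HH_G$, and for every $t\in\HH_X$ the distance from $Nt$ to $\MM_X$ is $o(N)$ as $N\to\infty$.
\end{enumerate}
\end{thm}

Notice that $\nu-\nu^*\in\R\Sigma$, so that its length is defined. The first part is proved in section \ref{sect:ineq}, and the second in sections \ref{sect:boundary} and \ref{sect:proof}.

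\subsection{Hyperbolic pencils}
In this subsection $\g$ is any semisimple Lie algebra, and $\kappa\colon\g\to\ft/W$ is the adjoint quotient. A morphism $f\colon\C^2\to\ft/W$ is a \emph{hyperbolic pencil} if it pulls back homogeneous invariants to forms of the same degree, and sends $\R^2$ into the image of $\ft_\R=\ft\cap i\mathfrak k$.

\begin{thm}\label{thm:lax}
For every hyperbolic pencil $f$ there exist Hermitian elements $A,A'\in\g$ such that $f(x,y)=\kappa(xA+yA')$.
\end{thm}

For $\mathfrak{sl}_n$ this is the Hermitian form of the Lax conjecture, see \cite{Vi93}, \cite{HV07}. A proof of that case by matrix factorization is in \cite{GKVW16}, and the idea of deducing Horn's inequalities from it is in \cite{Gu04}.

\begin{proof}
Let $K$ be the compact group with Lie algebra $\mathfrak k$, and let $*$ be the antilinear involution of $\g$ fixing the Hermitian elements. Call an element \emph{normal} if it is $K$-conjugate to an element of $\ft$. Put
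\[
F(\zeta)=f\left(\frac{\zeta+1}{2},\frac{\zeta-1}{2i}\right).
\]
For $\zeta=e^{2i\theta}$ the argument is $e^{i\theta}(\cos\theta,\sin\theta)$. So every $x\in\ft$ above $F(\zeta)$ satisfies $x=\zeta x^*$.

The discriminant has real codimension $2$ in the affine space $\ft/W$. Hence there are translates $F_k$ of $F$, converging to $F$, which avoid it on the unit circle. Using Kostant's section (\cite{Ko63}), lift $F_k$ to a polynomial map $\phi\colon\C\to\g$. For $|\zeta|=1$ the element $\phi(\zeta)$ is regular semisimple, so the elements of $G$ conjugating it to a normal element form a right translate of the connected manifold $KT$. These sets form a fibre bundle over the circle, which therefore has a smooth section.

By the Iwasawa decomposition of loop groups (\cite[Chapter 8]{PS86}), this section is a product $k(\zeta)g(\zeta)$, where $k$ has values in $K$ and $g$ extends to a holomorphic map from the disc to $G$. Then $\phi_k=\mathrm{Ad}(g)\phi$ is holomorphic on the disc, normal on the circle, and $\kappa\circ\phi_k=F_k$.

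By normality, the maps $\phi_k$ are uniformly bounded, and $\phi_k-\zeta\phi_k^*$ tends to $0$ uniformly on the circle. Write $\phi_k=\sum_{j\geq0}P_{k,j}\zeta^j$. Comparing Fourier coefficients, we find that $P_{k,j}\to0$ for $j\geq2$ and $P_{k,0}-P_{k,1}^*\to0$. By Montel's theorem a subsequence converges on the open disc to a map $P^*+\zeta P$, which lifts $F$. It remains to take $A=P+P^*$ and $A'=i(P-P^*)$, and to use homogeneity.
\end{proof}

\begin{lem}\label{lemma:inclusion}
For every wonderful variety we have $\HH_X\subseteq\HH_G$.
\end{lem}
\begin{proof}
Let $A,A'\in\g_X$ be Hermitian elements realizing $(\lambda,\mu,\nu)\in\HH_X$. The class of $xA+yA'$ in $\C\Sigma/W_X$, translated by the $W_X$-fixed vector $x(\lambda-\bar\lambda)+y(\mu-\bar\mu)$, is a point of $\Lambda_\C/W_X$. By proposition \ref{prop:knop}(1) we can map it to $\ft^*/W$ using $\omega$. We obtain a hyperbolic pencil for $\g$, with values $\omega(\lambda)$, $\omega(\mu)$, $\omega(\nu)$ at $(1,0)$, $(0,1)$, $(1,1)$. Theorem \ref{thm:lax} applies.
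\end{proof}

\section{The inequalities}\label{sect:ineq}

\subsection{Limits of products}

\begin{prop}\label{prop:limit}
Let $t_n=(\lambda_n,\mu_n,\nu_n)\in\MM_X$ and $N_n\to\infty$. If $t_n/N_n$ converges to $(\lambda,\mu,\nu)$, then $(\lambda,\mu,\nu)\in\HH_X$.
\end{prop}
\begin{proof}
The filtered algebra $\mathcal A=U(\hat\g)\otimes U(\hat\g)\otimes Z\otimes Z\otimes Z$ acts on $\Gamma(X,\BB)$ on the right: the element $u\otimes u'\otimes z\otimes z'\otimes z''$ sends $P$ to $z''\circ P\circ(uz\otimes u'z')$. The graded module $\gr\Gamma(X,\BB)$ is contained in $\C[E\times_XE]$, on which $\gr\mathcal A$ acts through the morphism
\[
\begin{array}{ccl}
E\times_XE&\longrightarrow&\hat\g^*\times\hat\g^*\times(\fa/W_X)^3\\
(e,e')&\longmapsto&\big(\Phi(e),\Phi(e'),\Psi(e),\Psi(e'),\Psi(e+e')\big).
\end{array}
\]
This morphism is proper. So its image $\mathcal Z$ is closed, and $\Gamma(X,\BB)$ is a finitely generated $\mathcal A$-module with characteristic variety contained in $\mathcal Z$. The same holds for the submodule generated by $m$. Consequently, if $J\subseteq\mathcal A$ is the annihilator of $m$, the common zeros of the symbols of the elements of $J$ lie in $\mathcal Z$.

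We construct such a zero. Let $p_n\colon V_{\lambda_n}\otimes V_{\mu_n}\to V_{\nu_n}$ be multiplication followed by projection. Choose Hermitian norms on the two factors which are invariant under the compact form, and a unit vector $\psi_n$ orthogonal to $\ker p_n$. Each $a\in\mathcal A$ defines an endomorphism $a_n$ of $V_{\lambda_n}\otimes V_{\mu_n}$, by evaluating the three copies of $Z$ at $(\lambda_n,\lambda_n)$, $(\mu_n,\mu_n)$, $(\nu_n,\lambda_n+\mu_n)$. If $a\in J$ then $p_na_n=0$, so $\langle a_n\psi_n,\psi_n\rangle=0$.

Let $\xi$ run through a basis of $\g\oplus\g$ made of Hermitian elements. The operators $\xi/N_n$ are self-adjoint and uniformly bounded, and their commutators tend to $0$ in norm. Along a subsequence, the expectations in $\psi_n$ of all monomials in these operators converge. The limit is a positive functional on $\Sym(\g\oplus\g)$ for which the generators are bounded. Hence it is integration against a probability measure $\tau$, compactly supported on pairs of Hermitian elements of $\g^*\cong\g$.

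For $a\in\mathcal A$ of degree $d$, the numbers $N_n^{-d}\langle a_n\psi_n,\psi_n\rangle$ converge to the integral with respect to $d\tau(A,A')$ of the symbol of $a$ at the point
\begin{equation}\label{eq:point}
\big((A,\lambda),\ (A',\mu),\ (\lambda,\lambda),\ (\mu,\mu),\ (\nu,\lambda+\mu)\big).
\end{equation}
For $a\in J$ this integral is zero. Since $J$ is a right ideal, it remains zero after multiplying the symbol by any polynomial in $(A,A')$. So the symbol vanishes on the support of $\tau$, and the point (\ref{eq:point}) lies in $\mathcal Z$ for some Hermitian $A,A'$.

Let $(e,e')$ be above it. For real $x,y$ the element $\Phi(xe+ye')$ is conjugate to a real point of $\ft^*\oplus\fc^*$. By proposition \ref{prop:knop}(3), $\Psi(xe+ye')$ is then the class of a real point of $\fa$. Projecting to $\C\Sigma/W_X$ we get a hyperbolic pencil for $\g_X$, with values $\bar\lambda,\bar\mu,\bar\nu$ at $(1,0)$, $(0,1)$, $(1,1)$. We conclude by theorem \ref{thm:lax}.
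\end{proof}

\subsection{Reduction modulo $p$}
The set $\MM_X$ need not be stable under addition (see section \ref{sect:examples}), so we cannot simply apply proposition \ref{prop:limit} to the multiples of a given triple. The next lemma is a substitute.

\begin{lem}\label{lemma:frobenius}
Let $(\lambda,\mu,\nu)\in\MM_X$. For every large prime $p$ there exists $\nu_p$ such that $(p\lambda,p\mu,\nu_p)\in\MM_X$ and $|\nu_p-p\nu|\leq2p|\rho|$.
\end{lem}
\begin{proof}
We work in $\C[G]$, using the split form of $G$ over $\Z$. Write
\[
f_\nu=\sum_ic_i\,(g_if_\lambda)(g_i'f_\mu),\qquad c_i\in\C,\quad g_i,g_i'\in G .
\]
These data are defined over a finitely generated subring of $\C$. So for large $p$ they are defined over a discrete valuation ring $O\subset\C$ whose residue field $k$ has characteristic $p$, and such that $f_\nu$ has non-zero image in $k[G]$.

The $G_O$-module $M=V_{p\lambda}V_{p\mu}\cap O[G]$ is free of finite rank, and $M\otimes k$ embeds in $k[G]$. Moreover $M$ contains $\sum_ic_i^p(g_if_\lambda)^p(g_i'f_\mu)^p$, whose reduction is that of $f_\nu^p$. Hence the simple module $L(p\omega(\nu))$ in characteristic $p$ is a composition factor of $M\otimes k$. Comparing characters, it is a composition factor of the Weyl module of highest weight $\chi=\omega(\nu_p)$, for some $\nu_p$ with $(p\lambda,p\mu,\nu_p)\in\MM_X$.

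To bound $\chi$ we use a standard formula (\cite[II.9]{Ja03}). Write weights as $\xi=\xi_0+p\xi_1$, with $\xi_0$ restricted. The composition series of the baby Verma module gives
\[
e^\chi\prod_{\alpha>0}\frac{1-e^{-p\alpha}}{1-e^{-\alpha}}=\sum_\xi n_\xi\,\mathrm{ch}L(\xi_0)\,e^{p\xi_1},
\]
where only weights of the left hand side occur. These satisfy $|\xi-\chi|\leq2p|\rho|$. Divide by $\prod(1-e^{-p\alpha})$ and sum over $W$. We find that the Weyl character of $\chi$ is the sum of the products of $n_\xi\,\mathrm{ch}L(\xi_0)$ with the Frobenius twist of the Weyl character of $\xi_1$.

The weights $\xi_1$ are bounded independently of $p$. So for large $p$ the Weyl character of $\xi_1$ is zero, or up to sign the character of a simple module. By Steinberg's tensor product theorem, some $\xi$ occurring above has $\xi_0=0$ and $\xi_1+\rho\in W(\omega(\nu)+\rho)$. Since $\chi+p\rho$ is dominant,
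\[
|p\omega(\nu)-\chi|=|p(\omega(\nu)+\rho)-(\chi+p\rho)|\leq|p(\xi_1+\rho)-(\chi+p\rho)|=|\xi-\chi| .\qedhere
\]
\end{proof}

The first part of theorem \ref{thm:main} follows: take for $\nu^*$ a limit point of $\nu_p/p$, and apply proposition \ref{prop:limit}.

\section{Boundary divisors}\label{sect:boundary}
In this section $X$ satisfies (P). Fix $\sigma\in\Sigma$, with $\alpha$ as in (P), and let $\varpi=\varpi_\sigma$ be the fundamental weight of $\alpha$. Notice that $(\sigma,\varpi)>0$.

\subsection{Invariant operators}
Let $\pi\colon X_\sigma\to G/Q$ be the projection given by (P). Write the Lie algebra of $Q$ as $\fl\oplus\fn$, with $\fl$ the standard Levi subalgebra and $\fn$ the nilradical. Let $\mathscr N$ be the line bundle on $G/Q$ whose space of sections is the simple module $V(\varpi)$. We denote by $\DD_\sigma$ and $\BB_\sigma$ the restrictions of $\DD$ and $\BB$ to $X_\sigma$. Since $\DD$ preserves the ideal $I$ of $X_\sigma$, the sheaf $\DD_\sigma$ is a sheaf of algebras, and the actions of \ref{subsect:operators} pass to the restrictions.

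The conjugates of $\fn$ form a subbundle $\fn^\circ$ of $\OO_{X_\sigma}\otimes\g$. The unipotent radical of $Q$ acts trivially on the fibre of $\pi$, and hence on the restriction to it of any linearized line bundle. This applies to the bundles $\mL_\lambda$ and to the normal bundle of $X_\sigma$, so $\fn^\circ$ maps to zero in $\TT|_{X_\sigma}$. Therefore $\fn^\circ$ acts by zero on linearized line bundles, on $\DD_\sigma$ by left multiplication, and on all their tensor products.

Let $\FF$ be one of these sheaves. As usual in the theory of $\DD$-modules on $G/Q$, the isotropy algebras act on $\pi_*\FF$ through their Levi quotients. This gives an action of the centre $Z(\fl)$ of $U(\fl)$, commuting with $\g$. We view $\zeta\in Z(\fl)$ as a polynomial function of the highest weight of an $\fl$-module. The following properties are checked in the fibre at the base point of $G/Q$.
\begin{itemize}
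\item[(a)] The centre $Z(\g)$ acts on $\pi_*\FF$ through the Harish-Chandra map $Z(\g)\to Z(\fl)$.
\item[(b)] For $\varphi\in V(\varpi)$ and $f\in\Gamma(\FF)$ we have $\zeta(\varphi f)=\varphi\,\zeta^+f$ in $\Gamma(\pi^*\mathscr N\otimes\FF)$, where $\zeta^+(\chi)=\zeta(\chi+\varpi)$.
\item[(c)] The central element $h\in\fl$ given by $h(\chi)=(\chi,\varpi)$ acts on tensor products by the Leibniz rule, and on $\mL_\eta|_{X_\sigma}$ by the scalar $(\eta,\varpi)$.
\end{itemize}
In particular $Z(\fl)$ maps to $\Gamma(\DD_\sigma)^G$. Let $Z_\sigma$ be the subalgebra generated by the images of $Z$ and $Z(\fl)$.

\begin{lem}\label{lemma:centre}
There is an injective homomorphism $Z_\sigma\to\C[\fa]$ which extends the inclusion of $Z$, and sends $\zeta\in Z(\fl)$ to the polynomial $(\nu,\lambda)\mapsto\zeta(\omega(\nu))$.
\end{lem}
\begin{proof}
The sheaf $\DD_\sigma$ acts on $\mL_\lambda\otimes I^k/I^{k+1}$. If $\lambda-k\sigma$ is sufficiently ample, the global sections of this line bundle are the sum of the images of the modules $s^\gamma V_\nu\subseteq\Gamma_\lambda$ such that $\sigma$ has coefficient $k$ in $\gamma$. On such an image, $z\in Z$ acts by $z(\nu,\lambda)$. By the Borel-Weil theorem on $G/Q$, an element $\zeta\in Z(\fl)$ acts by $\zeta(\omega(\nu))$. Since these points $(\nu,\lambda)$ are Zariski dense in $\fa$, the homomorphism is well defined.

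In local coordinates, a non-zero section of $\DD_\sigma$ acts on the above line bundles as a differential operator which depends polynomially on $(k,\lambda)$ and is not identically zero. For $\lambda-k\sigma$ sufficiently ample, global sections generate the jets of any prescribed order. So the section acts non-trivially on some space of global sections, and this proves injectivity.
\end{proof}

Thus $Z_\sigma$ is commutative. Since $\C[\fa]$ is integral over it, each of its characters is the evaluation at some point of $\fa$.

\subsection{Removing a spherical root}

\begin{definition}
For $u,v,w\in W_X$ consider the linear form on $\Lambda_\R^3$:
\[
\ell^\sigma_{u,v,w}(\lambda,\mu,\nu)=(w\nu-u\lambda-v\mu,\ \varpi_\sigma).
\]
We call it \emph{admissible} if it is non-positive on $\HH_G$.
\end{definition}

\begin{lem}\label{lemma:key}
There is an integer $N_0$ with the following property. Let $\lambda,\mu,\nu,\eta\in\N\Delta$ have all coefficients at least $N_0$, and suppose that
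\[
V_\nu\subseteq\Gamma_\eta V_\lambda V_\mu,\qquad V_\nu\not\subseteq\Gamma_{\eta-\sigma}V_\lambda V_\mu .
\]
Then there exist $u,v,w\in W_X$ such that $\ell^\sigma_{u,v,w}$ is admissible and
\begin{equation}\label{eq:wall}
(w\cdot\nu-u\cdot\lambda-v\cdot\mu,\ \varpi)=(\eta,\varpi).
\end{equation}
\end{lem}
\begin{proof}
\emph{Restriction to $X_\sigma$.} Consider the surjection $\OO_X\otimes\Sym(\hat\g\oplus\hat\g)\to\gr\BB$ as a map of coherent sheaves on $X\times\hat\g^*\times\hat\g^*$. The colours define a finite morphism from $X$ to a product of projective spaces, so Serre's vanishing theorem applies as soon as all coefficients of $\eta$ are large. By induction on the order, we get for large $N_0$:
\[
H^1(X,\mL_\eta\otimes\BB)=0,\qquad\Gamma(X,\mL_\eta\otimes\BB)=\Gamma_\eta\,m\,\big(U(\hat\g)\otimes U(\hat\g)\big),
\]
and the same with $\eta-\sigma$ in place of $\eta$. Put $\mL'=\mL_\eta|_{X_\sigma}\otimes\pi^*\mathscr N^{-1}$. We may also assume that $V(\varpi)\otimes\Gamma(\mL')\to\Gamma(X_\sigma,\mL_\eta)$ is surjective.

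Applying an operator and projecting on $V_\nu$ defines a map
\[
\Gamma(X,\mL_\eta\otimes\BB)\longrightarrow\Hom(V_\lambda\otimes V_\mu,V_\nu).
\]
By our hypotheses it is non-zero, and it vanishes on $s^\sigma\Gamma(X,\mL_{\eta-\sigma}\otimes\BB)$. So it factors through $\Gamma(X_\sigma,\mL_\eta\otimes\BB_\sigma)$.

Consider all linear maps from the latter space to $\Hom(V_\lambda\otimes V_\mu,V_\nu)$ which commute with the two right actions and the left action of $U(\hat\g)$ and of $Z$. Here $V_\nu$ is viewed inside $\Gamma_{\lambda+\mu+\eta}$. These maps form a non-zero finite-dimensional space, on which three copies of $Z_\sigma$ act and commute. Let $R$ be a common eigenvector. By lemma \ref{lemma:centre} and proposition \ref{prop:knop}(2), its three characters are given by points of $\fa$ with first coordinates $u\cdot\lambda$, $v\cdot\mu$ and $w\cdot\nu$, for some $u,v,w\in W_X$.

For a section $\varphi$ of $\mL_\eta|_{X_\sigma}$, property (c) gives
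\[
h\circ(\varphi m)=(\eta,\varpi)\,\varphi m+\varphi m\circ(h\otimes1+1\otimes h).
\]
We can choose $\varphi$ with $R(\varphi m)\neq0$, and applying $R$ we get (\ref{eq:wall}).

\emph{Three isotypic components.} Choose $\varphi'\in\Gamma(\mL')$ such that the map
\[
q\colon V(\varpi)\otimes V_\lambda\otimes V_\mu\to V_\nu,\qquad q(\varphi\otimes f\otimes f')=R(\varphi\varphi'm)(f\otimes f')
\]
is non-zero. It need not be equivariant. Let $z\in Z(\g)$, with coproduct $\sum z'\otimes z''$. By (a) and (b), we have $\sum(z'\varphi)z''=\varphi z^+$ in $\Gamma(\pi^*\mathscr N\otimes\DD_\sigma)$. Hence, as a function on $V(\varpi)\otimes V_\lambda$, the map $q$ factors through the isotypic component with infinitesimal character $u(\omega(\lambda)+\rho)+\varpi$. The same holds for $V(\varpi)\otimes V_\mu$ and $v$.

Next, $R$ gives a $\g$-equivariant map from $\Gamma(\mL'\otimes\BB_\sigma)$ to $V(\varpi)^*\otimes V_\nu$, for each fixed $f\otimes f'$. By (a) and (b) again, its image lies in the isotypic component with infinitesimal character $w(\omega(\nu)+\rho)-\varpi$.

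Write the highest weights of these three components as $\omega(\lambda)+a_1$, $\omega(\mu)+a_2$ and $\omega(\nu)-a_3$, where the $a_i$ are weights of $V(\varpi)$. For some $x\in W$ we have
\[
\omega(\lambda)+\rho+a_1=x\big(\omega(\lambda)+\rho+u^{-1}\varpi\big).
\]
Then $|\omega(\lambda)-x\omega(\lambda)|\leq2|\rho|+2|\varpi|$. If $N_0$ is large, this forces $x$ to fix $\omega(\lambda)$, and thus the whole of $\omega(\Lambda)$. Therefore $a_1-u^{-1}\varpi$ is orthogonal to $\omega(\Lambda)$. In the same way, so are $a_2-v^{-1}\varpi$ and $a_3-w^{-1}\varpi$.

\emph{Admissibility.} We adapt the classical argument of Hersch and Zwahlen (\cite{HZ62}). Let $B_1,B_2,B_3$ be Borel subgroups. For $i=1,2$ let $F_i\subseteq V(\varpi)$ be the $B_i$-stable subspace spanned by the weight spaces of weight $a\not\leq a_i$, relative to $B_i$. Let $F_3$ be spanned by the weight spaces of weight $a\not\geq a_3$, where now $B_3$ plays the role of $B_-$. It is $B_3$-stable.

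Let $f\in V_\lambda$, $f'\in V_\mu$, $f''\in V_\nu^*$ be eigenvectors of $B_1,B_2,B_3$. The highest weights of the $G$-module generated by $F_1\otimes f$ are among the weights of $F_1\otimes f$, so they differ from $\omega(\lambda)+a_1$. Hence the linear form $\varphi\mapsto\langle f'',q(\varphi\otimes f\otimes f')\rangle$ vanishes on $F_1$. It vanishes on $F_2$ for the same reason, and on $F_3$ by the same argument with lowest weights. For general Borel subgroups this form is non-zero. Thus $F_1+F_2+F_3\neq V(\varpi)$ for general triples, and hence for all triples, since the condition is closed.

Now let $(\lambda',\mu',\nu')\in\HH_G$ be realized by Hermitian elements $A$, $A'$, $A+A'$. Choose the three Borel subgroups so that these elements are respectively dominant, and take a unit vector $\varphi$ orthogonal to $F_1+F_2+F_3$. Then
\[
(\nu',a_3)\leq\langle(A+A')\varphi,\varphi\rangle=\langle A\varphi,\varphi\rangle+\langle A'\varphi,\varphi\rangle\leq(\lambda',a_1)+(\mu',a_2).
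\]
This says that $\ell^\sigma_{u,v,w}(\lambda',\mu',\nu')\leq0$.
\end{proof}

\section{End of the proof of Theorem \ref{thm:main}}\label{sect:proof}

\subsection{Multiplication by a fixed module}
The two lemmas of this subsection hold for any wonderful variety. For $\eta\in C$ put
\[
\Omega(\eta)=\{\beta\in\Lambda_\R\;|\;\eta-w\beta\in\R_{\geq0}\Sigma\text{ for all }w\in W_X\}.
\]
This is the convex hull of $W_X\eta$.

\begin{lem}\label{lemma:pieri}
Let $\eta\in\N\Delta$.
\begin{enumerate}
\item If $V_{\nu'}\subseteq\Gamma_\eta V_\nu$, then $\nu'-\nu\in\Omega(\eta)$.
\item For each $w\in W_X$ there is a non-zero polynomial $P$ on $\Lambda_\R$ such that $V_{\nu+w\eta}\subseteq V_\eta V_\nu$ for all $\nu\in\N\Delta$ with $P(\nu)\neq0$.
\end{enumerate}
\end{lem}
\begin{proof}
Put $M=\Hom_G(V_\eta,\Gamma(X,\mL_\eta\otimes\DD))\otimes_Z\C[\fa]$. It is a torsion-free $\C[\fa]$-module, because $\C[\fa]$ is free over $Z$. The group $W_X$ acts on it by the dot action on the second factor, and this commutes with the action $L_z$ of $z\in Z$ by left composition. Multiplication of sections is a $W_X$-invariant element $m_\eta\in M$. At an integral point $\chi$, each $D\in M$ specializes to a map $D(\chi)$ defined on $V_\eta\otimes V_\chi$.

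We claim that if $D\neq0$, then $D(\chi)\neq0$ for all integral $\chi$ outside a hypersurface. Write $D=\sum D_j\otimes e_j$, where the $e_j$ form a basis of $\C[\fa]$ over $Z$ whose top parts $e_j^0$ form a basis over $\C[\fa]^{W_X}$. Choose $\varphi\in V_\eta$ with some $D_j(\varphi)\neq0$. The value at $y$ of $D(\chi)(\varphi\otimes gf_\chi)/gf_\chi$ is a polynomial in $\chi$. Its part of degree $\max_j(\mathrm{ord}\,D_j(\varphi)+\deg e_j)$ is
\[
\sum_j\mathrm{symb}(D_j(\varphi))\big(d\log(gf_\chi)(y)\big)\,e_j^0(\chi),
\]
where the sum is over the indices attaining the maximum. The $e_j^0$ are linearly independent on a general $W_X$-orbit. So by proposition \ref{prop:knop}(4) this sum is non-zero for some $g,y$, which proves the claim.

Let $\Pi\subset\eta+\R\Sigma$ be a finite $W_X$-stable set containing all $\beta$ such that $V_{\nu+\beta}\subseteq V_\eta V_\nu$ for some $\nu$. For $z\in Z$ put $z_\beta(\chi)=z(\chi+(\beta,\eta))$. By the claim, $\prod_{\beta\in\Pi}(L_z-z_\beta)m_\eta=0$.

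Take first for $z$ the Casimir operator, so that the $z_\beta$ are distinct. The minimal polynomial of $L_z$ on $m_\eta$, over the field $\C(\fa)$, is $W_X$-invariant. So its roots are the $z_\beta$ for $\beta$ in a $W_X$-stable subset $\Pi_0\subseteq\Pi$. If $\beta\in\Pi_0$, we apply the claim to $\prod_{\beta'\in\Pi\setminus\{\beta\}}(L_z-z_{\beta'})m_\eta$, and find that $V_{\nu+\beta}$ occurs in $V_\eta V_\nu$ for $\nu$ outside a hypersurface. If $\beta\notin\Pi_0$, it can occur only on a hypersurface. In particular $\eta\in\Pi_0\subseteq\eta-\N\Sigma$. This proves (2), and shows that $\Pi_0\subseteq\Omega(\eta)$.

Using the claim once more, $\prod_{\beta\in\Pi_0}(L_z-z_\beta)m_\eta=0$ for every $z\in Z$. So if $V_{\nu'}\subseteq V_\eta V_\nu$, then $\nu'+\bar\rho$ is the dominant $W_X$-conjugate of $\nu+\bar\rho+\beta$, for some $\beta\in\Omega(\eta)$. If $\nu+\bar\rho+\beta$ pairs negatively with $\sigma\in\Sigma$, the reflection $s_\sigma$ replaces $\beta$ by a point of the segment $[\beta,s_\sigma\beta]$, which is still in $\Omega(\eta)$. Hence $\nu'-\nu\in\Omega(\eta)$. Part (1) follows, because $\Omega(\eta')\subseteq\Omega(\eta)$ whenever $V_{\eta'}\subseteq\Gamma_\eta$.
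\end{proof}

The zeros of $P$ can be crossed using Cartan products, at a negligible cost.

\begin{lem}\label{lemma:path}
Let $\eta\in\N\Delta$ be non-zero, $w\in W_X$ and $\varepsilon>0$. Suppose that $\nu$ and $\nu+\varepsilon w\eta$ lie in $C^\circ$, and let $\nu_n\in\N\Delta$ satisfy $\nu_n/N_n\to\nu$, where $N_n\to\infty$. Then there exist $\nu_n',\eta_n\in\N\Delta$ such that
\[
V_{\nu_n'}\subseteq\Gamma_{\eta_n}V_{\nu_n},\qquad\nu_n'/N_n\to\nu+\varepsilon w\eta,\qquad\eta_n/N_n\to\varepsilon\eta .
\]
\end{lem}
\begin{proof}
Take $P$ as in lemma \ref{lemma:pieri}(2); we may assume that it is real. Let $P_0$ be the product of the distinct irreducible factors of its top homogeneous part. We approximate the segment $[\nu,\nu+\varepsilon w\eta]$ by a polygonal path in $C^\circ$, starting at $\nu$ and having edges of two kinds. Those of the first kind have direction $w\eta$ and do not meet $\{P_0=0\}$. Those of the second kind have direction in $C$ and arbitrarily small total length.

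After a small general step with direction in $C$, the translated segment meets $\{P_0=0\}$ only transversally, at finitely many smooth points. Let $x$ be the first one. The form $dP_0(x)$ is non-zero and vanishes at $x\in C^\circ$, so it takes both signs on $C$. Choose $\theta\in C$ where it has the same value as on $w\eta$. For small $\delta>0$, replace the piece from $x-\delta w\eta$ to $x+\delta w\eta$ by the step $2\delta\theta$, and translate the rest of the segment accordingly. This step crosses the hypersurface, and the remaining crossings stay transversal, with their number reduced by one. Repeating this gives the path.

Now follow the path dilated by $N_n$, starting from $\nu_n$. Along an edge of the first kind $P$ does not vanish for large $n$, so we can advance by $w\eta$ repeatedly, multiplying each time by $V_\eta$. Along the other edges we use the inclusions $V_{\lambda+\theta}\subseteq V_\theta V_\lambda$. The product of all the factors used is contained in $\Gamma_{\eta_n}$, where $\eta_n$ is the sum of their degrees. We conclude by letting the approximation improve slowly with $n$.
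\end{proof}

\subsection{Filling the cone}
Suppose that $X$ satisfies (P). Any sequence $N_n\to\infty$ has a subsequence along which the closed sets $\MM_X/N_n$ converge, in the sense of Kuratowski, to a closed set $\MM_\infty$. We will prove that
\begin{equation}\label{eq:goal}
\HH_G\subseteq\MM_\infty .
\end{equation}
This suffices. Indeed $\MM_\infty\subseteq\HH_X\subseteq\HH_G$ by proposition \ref{prop:limit} and lemma \ref{lemma:inclusion}, so the three sets are then equal, for every such subsequence. Moreover $\MM_X\subseteq\HH_G$, since $V_\lambda V_\mu$ is a quotient of $V_\lambda\otimes V_\mu$.

Fix $\lambda,\mu\in C^\circ$ in general position, in the following sense: if one of the forms $\ell=\ell^\sigma_{u,v,w}$ satisfies $\ell(\lambda,\mu,\lambda+\mu)=0$, then it does so for all pairs $(\lambda,\mu)$. Put
\[
H=\{\nu\;|\;(\lambda,\mu,\nu)\in\HH_G\},\qquad F=\{\nu\;|\;(\lambda,\mu,\nu)\in\MM_\infty\}.
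\]
The set $F$ is closed and contains $\lambda+\mu$. By (\ref{eq:vertex}), the polytope $H$ has non-empty interior $H^\circ$ in $\lambda+\mu+\R\Sigma$, and $H^\circ\subseteq C^\circ$. By density it is enough to show that $H^\circ\subseteq F$. No admissible form is constant on $H$, because $(\sigma,\varpi_\sigma)>0$. So they are all negative on $H^\circ$.

Let $\gamma_0=\sum_{\sigma\in\Sigma}\sigma$, and let $w_0$ be the longest element of $W_X$. Choose $\eta\in\N\Delta$ so large that the box $\square=\eta-\sum_{\sigma}[0,1]\sigma$ lies in $C^\circ$, and that
\begin{equation}\label{eq:eta}
(w_0\eta,\varpi_\sigma)<(\eta',\varpi_\sigma)\quad\text{for all }\eta'\in\square,\ \sigma\in\Sigma .
\end{equation}

\begin{lem}\label{lemma:move}
Suppose that $\nu\in F\cap H^\circ$ and $w\in W_X$, or that $\nu=\lambda+\mu$ and $w=w_0$. For all small $\varepsilon>0$ there is $\nu''\in F$ such that
\[
\nu''-\nu\in w(\varepsilon\gamma_0+\R_{\geq0}\Sigma),\qquad|\nu''-\nu|=O(\varepsilon).
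\]
\end{lem}
\begin{proof}
We first check that for small $\varepsilon$, each admissible form $\ell=\ell^\sigma_{u,v,w'}$ satisfies
\begin{equation}\label{eq:free}
\ell(\lambda,\mu,\nu+\varepsilon w\eta)<\varepsilon(\eta',\varpi_\sigma)\quad\text{for all }\eta'\in\square .
\end{equation}
This is clear if $\ell(\lambda,\mu,\nu)<0$. Otherwise $\nu=\lambda+\mu$, and general position gives $\ell(\lambda',\mu',\nu')=(w'(\nu'-\lambda'-\mu'),\varpi_\sigma)$ identically. By admissibility and (\ref{eq:vertex}) we have $(w'\tau,\varpi_\sigma)\geq0$ for all $\tau\in\Sigma$. So $w'$ fixes the projection of $\varpi_\sigma$ on $\R\Sigma$, which is dominant. The left hand side of (\ref{eq:free}) is then $\varepsilon(w_0\eta,\varpi_\sigma)$, and (\ref{eq:eta}) applies.

Choose $(\lambda_n,\mu_n,\nu_n)\in\MM_X$ converging to $(\lambda,\mu,\nu)$ after division by $N_n$. With $\nu_n'$ and $\eta_n$ as in lemma \ref{lemma:path}, we have
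\[
V_{\nu_n'}\subseteq\Gamma_{\eta_n}V_{\lambda_n}V_{\mu_n}.
\]
Subtract from $\eta_n$ each spherical root $\lfloor\varepsilon N_n\rfloor$ times, one root at a time. For large $n$ the inclusion survives every step. Otherwise lemma \ref{lemma:key} would give an equation (\ref{eq:wall}) for infinitely many $n$; dividing by $N_n$ and passing to a limit, we would contradict (\ref{eq:free}).

So there is $\nu_n''$ such that $(\lambda_n,\mu_n,\nu_n'')\in\MM_X$ and $V_{\nu_n'}\subseteq\Gamma_{\eta_n-\lfloor\varepsilon N_n\rfloor\gamma_0}V_{\nu_n''}$. Let $\nu''\in F$ be a limit point of $\nu_n''/N_n$. Lemma \ref{lemma:pieri}(1) gives
\[
\nu+\varepsilon w\eta-\nu''\in\varepsilon\,\Omega(\eta-\gamma_0),
\]
and both assertions follow.
\end{proof}

We apply the lemma first to $\nu=\lambda+\mu$ and $w_0$. The resulting point $\nu''$ is close to $\lambda+\mu$, and $\lambda+\mu-\nu''$ has positive coefficients on all spherical roots. By (\ref{eq:vertex}) it lies in $H^\circ$. Thus $F$ meets $H^\circ$.

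Suppose that $F$ does not contain $H^\circ$. Then $F$ has a boundary point in $H^\circ$. Choose $\nu^*\in H^\circ\setminus F$ so close to it that a point $\nu\in F$ nearest to $\nu^*$ also lies in $H^\circ$. Let $w\in W_X$ be such that $d=w^{-1}(\nu^*-\nu)\in\R\Sigma$ is dominant, and take $\nu''$ as in lemma \ref{lemma:move}. Then
\[
|\nu^*-\nu''|^2\leq|\nu^*-\nu|^2-2\varepsilon(\gamma_0,d)+O(\varepsilon^2).
\]
Since $(\gamma_0,d)>0$, for small $\varepsilon$ this contradicts the choice of $\nu$. This proves (\ref{eq:goal}), and theorem \ref{thm:main}.

\section{Two examples}\label{sect:examples}
The second part of theorem \ref{thm:main} cannot be made exact. Let $X=\p^1\times\p^1$ and $G=SL_2$, with colours $D^+,D^-$ and spherical root $\sigma=D^++D^-$. The triples $(D^+,D^-,0)$, $(D^-,0,D^-)$ and $(0,D^+,D^+)$ are in $\MM_X$. Their sum $(\sigma,\sigma,\sigma)$ is in $\HH_X$ but not in $\MM_X$, because the adjoint module does not occur in its own symmetric square.

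Without condition (P), the cone $\HH_X$ can be strictly smaller than $\HH_G$. Let $X$ be the model wonderful variety of $SL_5$ (\cite{Lu07}). Here $\omega$ identifies the colours with the fundamental weights, and the spherical roots are $\sigma_i=\alpha_i+\alpha_{i+1}$ for $i=1,2,3$. The group $W_X$ permutes separately the coordinates of odd index and those of even index. Put
\[
\mu=N(2,1,0,-1,-2),\qquad\lambda=10\mu,\qquad\nu=\lambda+N(1,-2,0,2,-1).
\]
Then $\lambda+\mu-\nu=N(\sigma_1+3\sigma_2+\sigma_3)$, and $V_\nu$ occurs in $V_\lambda\otimes V_\mu$ because $\nu-\lambda\in W\mu$. On the other hand, if $(\lambda,\mu,\nu^*)\in\HH_X$ then the second coordinate of $\nu^*-\lambda$ is at least $-N$. So for large $N$ theorem \ref{thm:main} shows that $V_\nu$ does not occur in $V_\lambda V_\mu$.

\end{document}
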